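\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\md}{\mathrm{mod}\,}
\newcommand{\smd}{\underline{\mathrm{mod}}\,}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\sgr}{\underline{\mathrm{gr}}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\no}{\medskip\noindent\refstepcounter{subsubsection}\textbf{\thesubsubsection}\quad}
\newcommand{\Pf}{\smallskip\noindent\textbf{Proof.} }
\newcommand{\eop}{\hfill$\Box$}

\title{\bf Repetitive equivalences and the number of simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over an algebraically closed field of arbitrary characteristic, we prove the Auslander--Reiten conjecture on the number of non-projective simple modules whenever one of the two stably equivalent algebras is positively graded, or is a graded selfinjective algebra whose Nakayama functor has no periodic simple graded module. This includes all trivial extensions. We also prove that repetitive equivalent algebras without simple blocks have the same number of simple modules.
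\end{abstract}

\section{Introduction}

A tilting module has as many non-isomorphic indecomposable summands as there are simple modules, because it induces a derived equivalence and hence an isomorphism of Grothendieck groups \cite{Ha}. Wakamatsu \cite{W1} extended tilting theory to modules of infinite projective dimension. Under a finiteness condition, such a module still induces a stable equivalence between trivial extensions \cite{W2}. Wei \cite{We} called these modules good and proved that they induce repetitive equivalences, that is, equivalences between the stable categories of repetitive algebras. Chen and Wei \cite{CW} showed that these functors are triangle equivalences.

If repetitive equivalences are to take the place of derived equivalences, they should preserve the number of simple modules. The argument with Grothendieck groups is no longer available: these groups are now cokernels of Cartan matrices, and do not record the size of the matrices. For arbitrary Wakamatsu-tilting modules the count is in fact false, see \ref{sharp}.

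The problem belongs to the conjecture of Auslander and Reiten \cite{ARS} that stably equivalent algebras have the same number of non-projective simple modules. Mart\'{\i}nez-Villa proved this conjecture in finite representation type \cite{M2} and reduced it to selfinjective algebras \cite{M3}. It is known for special biserial \cite{AZ}, quadratic monomial \cite{CX} and selfinjective biserial algebras \cite{Bi}. For stable equivalences of Morita type it amounts to the invariance of the dimension of Hochschild homology in degree zero \cite{LZZ}. It would follow if all simple-minded systems over an algebra had the same cardinality \cite{KL,CKL}.

We write $|A|$ for the number of simple $A$-modules. A $\Z$-grading of a selfinjective algebra is called \emph{aperiodic} if the Nakayama functor $\nu$ satisfies $\nu^rS\not\simeq S$ for all simple graded modules $S$ and all $r>0$. Negative degrees are allowed, and the part of degree zero is arbitrary. Every trivial extension has such a grading.

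\medskip\noindent\textbf{Main Theorem}\ \ {\it Let $A$ be a finite-dimensional algebra over an algebraically closed field of arbitrary characteristic.

$(1)$ If $A$ is selfinjective and has an aperiodic grading, then every simple-minded system in $\smd A$ has $|A|$ elements.

$(2)$ Suppose that $A$ is as in $(1)$, or that $A$ has a non-negative grading with $A_0$ semisimple. Then every algebra stably equivalent to $A$ has as many non-projective simple modules as $A$.}

\medskip
The second algebra need not be graded, and the equivalence need not be of Morita type or even triangulated. For repetitive equivalences we obtain the following.

\medskip\noindent\textbf{Proposition}\ \ {\it Let $R$ and $S$ be finite-dimensional algebras over an algebraically closed field. Then $|R|=|S|$ in each of the following cases.

$(1)$ The repetitive categories of $R$ and $S$ are triangle equivalent.

$(2)$ They are equivalent as additive categories, and $S$ has no simple block.

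$(3)$ $S$ is the endomorphism algebra of a good Wakamatsu-tilting $R$-module.}

\medskip
We do not prove the conjecture in general. The grading is used in an essential way, and fields that are not algebraically closed are not treated.

The proof expresses the difference of the two numbers of simple modules as a state sum on a torus. Computing this sum on the hexagonal and on the square grid, and comparing the rotations of the two grids, shows that it vanishes. A sum with values in a field of characteristic $p$ can only give a congruence modulo $p$. We therefore lift the structure constants one by one to the Witt vectors, without lifting the algebras, and use a large torus on which the errors cancel modulo a high power of $p$. The comparison survives this step because we carry it out with the \emph{maximum} of a height function, which is invariant under translations.

The state sums are modelled on those of \cite{FHK}, and the comparison was suggested by the $1/12$-axiom of \cite{LS}. The congruences are the usual ones behind Witt vectors, see \cite{DS}. Further sources are named where they are used.

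Section 2 collects what we need on repetitive categories and simple-minded systems. In Section 3 we turn a simple-minded system into an extension of algebras. Section 4 contains the proofs of the results above, and Section 5 gives examples.

\medskip\noindent\textbf{Conventions}\ \ The field $k$ is algebraically closed. Algebras are finite-dimensional over $k$, and modules are finite-dimensional left modules. Graded means $\Z$-graded. The category of graded $A$-modules is $\gr A$, with degree shift $\langle1\rangle$. We put $D=\Hom_k(-,k)$ and $\otimes=\otimes_k$.

\section{Repetitive categories and simple-minded systems}

\subsection{Graded selfinjective algebras}

\no Let $A$ be a graded selfinjective algebra. The stable categories $\smd A$ and $\sgr A$ are triangulated, with Serre functor $\nu\Omega$. For graded modules $X$ and $Y$, the space $\sHom_A(X,Y)$ is the direct sum of the spaces of morphisms $X\to Y\langle i\rangle$ in $\sgr A$.

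The trivial extension $T(R)=R\oplus DR$ is graded by putting $DR$ in degree one. Then $\nu$ is a shift by one degree, and $\sgr T(R)$ is the stable category of the repetitive algebra of $R$ \cite{Ha}. As in \cite{We}, we call it the repetitive category of $R$.

A symmetrizing form on a graded algebra $A$ has \emph{degree} $a$ if it vanishes on $A_i$ for all $i\ne a$.

\no\label{orbit}\textbf{Lemma} {\it If the grading of $A$ is aperiodic, there are a basic graded algebra $A'$ with a symmetrizing form of degree $1$, and an equivalence $\gr A\simeq\gr A'$ which takes orbits of $\nu$ to orbits of $\langle1\rangle$.}

\Pf The functor $\nu$ acts as an automorphism on a skeleton of the indecomposable graded projectives, freely and with finitely many orbits. Let $Q$ be the sum of representatives of the orbits, and let $A'$ be the opposite of the orbit algebra $\bigoplus_i\Hom_{\gr A}(Q,\nu^iQ)$. As the $\nu^iQ$ are projective generators, $X\mapsto\bigoplus_i\Hom_{\gr A}(Q,\nu^iX)$ is the required equivalence. It takes simple objects to modules of dimension one.

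For graded projectives, the natural perfect pairing between maps $f:Q_1\to Q_2$ and $g:Q_2\to\nu Q_1$ has the form $t(gf)$, where $t(gf)=t(\nu(f)g)$. Taking $g=1$ shows that $t$ is $\nu$-invariant. Hence $t:\Hom_{\gr A}(Q,\nu Q)\to k$ is a symmetrizing form of $A'$. \eop

\no\label{slope}Suppose that $A$ is connected, and choose $r>0$ such that $\nu^r$ fixes the ungraded simple modules. Then \emph{there is one integer $s$ with $\nu^rS\simeq S\langle s\rangle$ for all simple graded modules $S$}. Indeed, if $S$ and $S'$ are shifted by $s$ and $s'$, the finite set of integers $i$ with $\Ext^1_{\gr A}(S,S'\langle i\rangle)\ne0$ is stable under adding $s'-s$. The grading is aperiodic exactly when $s\neq0$.

A non-negative grading with $A\ne A_0$ is aperiodic. For the socle of an indecomposable graded projective lies in a degree at least that of its top, and $s=0$ would force equality for all of them.

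\subsection{Simple-minded systems}

\no A set $\X$ of objects of a triangulated $k$-category is a \emph{simple-minded system} if $\End(X)=k$ and $\Hom(X,X')=0$ for $X\neq X'$ in $\X$, and the closure of $\X\cup\{0\}$ under extensions is the whole category \cite{KL,Du}. In $\smd A$ we represent its members by indecomposable modules. There it is finite, because finitely many of its members already generate the simple modules.

The next lemma is essentially known, see \cite{KL} and \cite[Chapter X]{ARS}. We need it for graded modules as well. The ungraded case is included by ignoring gradings.

\no\label{add}\textbf{Lemma} {\it Let $A$ and $B$ be graded selfinjective algebras, where $B$ has no simple block, and let $F:\sgr B\to\sgr A$ be an additive equivalence.

$(1)$ The images of the simple objects form a simple-minded system.

$(2)$ If $F$ is a triangle functor, or if no indecomposable projective $B$-module has length two, then $F\nu X\simeq\nu FX$ for all $X$.}

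\Pf Let $X\xrightarrow{g}Y\xrightarrow{f}Z\to$ be a triangle with $Z$ indecomposable and $f\ne0$. Then $g$ is a right minimal weak kernel of $f$. Otherwise $g$ would vanish on a nonzero summand, so that $\Omega Z\to X$ would be a split monomorphism and $f=0$. Right minimal weak kernels are unique and are preserved by $F$. Hence $Fg$ and $Ff$ are consecutive maps of a triangle.

(1) An epimorphism from an indecomposable non-projective module onto a simple module is nonzero in the stable category. So generation follows by induction on length. Orthogonality is clear, and $\End(FS)=k$ for simple $S$ because it is a finite field extension of $k$.

(2) The image of an indecomposable $X$ under the Serre functor is the indecomposable $Y$ such that the socle of $\Hom(-,Y)$ is the simple functor at $X$. So it is enough to show $F\Omega X\simeq\Omega FX$. Under the second hypothesis, the almost split sequence ending in $X$ provides an irreducible map $f:Y\to X$ with $Y$ indecomposable and non-projective. In the triangle $\Omega X\to Y'\xrightarrow{g}Y\xrightarrow{f}X$, both $f$ and $g$ are nonzero. Apply the first paragraph twice. \eop

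\section{Stable extensions}

\subsection{From simple-minded systems to extensions}

\no\textbf{Definition} {\it A {\bf stable extension} is an inclusion $A\subseteq B$ of graded selfinjective algebras without simple blocks, such that ${}_AB$ is projective and restriction induces an equivalence $\smd B\to\smd A$.}

\medskip
The gradings may be trivial. That stable equivalences of Morita type can be given by restriction is due to Dugas and Mart\'{\i}nez-Villa \cite{DM}. The following construction is the description of filtered modules by Maurer--Cartan elements, familiar from \cite{La,KKO}.

\no\label{real}\textbf{Proposition} {\it Let $A$ be a graded selfinjective algebra without simple blocks, and let the graded modules $X_1,\dots,X_m$ form a simple-minded system in $\smd A$. Then there is a stable extension $A\subseteq B$ whose simple modules restrict to $X_1,\dots,X_m$, compatibly with the gradings.}

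\Pf Let $C^r_{ij}=\Hom_k(A^{\otimes r},\Hom_k(X_i,X_j))$ be the Hochschild complex, with differential $d$. Choose a graded complement $V_{ij}$ of $dC^0_{ij}$ in $C^1_{ij}$. Let $Q$ be the quiver with an arrow $v^*:i\to j$ of degree $-\deg v$ for each $v$ in a homogeneous basis of $V_{ij}$. For a nilpotent representation $U$ of $Q$, put
$$\Phi U=\bigoplus_iX_i\otimes U_i,\qquad c\cdot(x\otimes u)=cx\otimes u+\sum_vv(c)(x)\otimes v^*u\quad(c\in A).$$
Associativity of this action is a set of homogeneous relations on $Q$. When they hold, $1$ acts as a unipotent idempotent, so $\Phi U$ is a module. Let $\mathcal H$ be the abelian category of finite-dimensional nilpotent representations satisfying the relations. The exact functor $\Phi:\mathcal H\to\md A$ takes the simple objects to the $X_i$. Consider
$$\Phi^0:\Hom_{\mathcal H}(U,U')\to\sHom_A(\Phi U,\Phi U'),\qquad\Phi^1:\Ext^1_{\mathcal H}(U,U')\to\Ext^1_A(\Phi U,\Phi U').$$

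\emph{Step 1: $\Phi^1$ is surjective.} The Hochschild complex of $\Hom_k(\Phi U,\Phi U')$ is $\bigoplus C_{ij}\otimes\Hom_k(U_i,U'_j)$. Composition series of $U$ and $U'$ filter it, and the associated graded differential is $d\otimes1$. Hence the coboundaries map onto $\bigoplus(C^1_{ij}/V_{ij})\otimes\Hom_k(U_i,U'_j)$. Every $1$-cocycle is thus cohomologous to one in $\bigoplus V_{ij}\otimes\Hom_k(U_i,U'_j)$, and such a cocycle defines an extension in $\mathcal H$.

\emph{Step 2: $\Phi^0$ is surjective and $\Phi^1$ is injective.} For simple $U$ and $U'$ this follows from orthogonality and from $V_{ij}\cap dC^0_{ij}=0$. In general both statements follow together by induction on the lengths, applying the four lemmas to the six-term exact sequences.

\emph{Step 3.} By Step 1, the objects $\Phi U$ are closed under extensions in $\smd A$, so they exhaust it. Given $U$, choose $U'$ with $\Phi U'\simeq\Omega\Phi U$ in $\smd A$. By Step 1 there is an exact sequence $0\to U'\to U''\to U\to0$ with $\Phi U''$ projective. By Step 2, $U''$ is projective and injective. So $\mathcal H$ has a projective generator, which is injective and has projective image. It is killed by all paths of some length. Hence $\mathcal H=\md B'$ for a finite-dimensional graded selfinjective algebra $B'$. The triangle functor $\smd B'\to\smd A$ induced by $\Phi$ is dense and bijective on $\Ext^1$, so it is an equivalence. As no $X_i$ is projective, $B'$ has no simple block.

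The graded bimodule $M=\Phi B'=\bigoplus X_i\otimes e_iB'$ is a progenerator on the right. Put $B=\End(M_{B'})$. Then $\Phi$ is a Morita equivalence followed by restriction along $A\to B$. Every simple $A$-module is a summand of a restricted module, so ${}_AB$ is a projective generator and $A\to B$ is injective. \eop

\no\label{bim}\textbf{Lemma} {\it For a stable extension, the $A$-bimodule $B/A$ and the $B$-bimodule $\mathrm{Ker}(B\otimes_AB\to B)$ are projective. In particular, $A\to B$ and $B\otimes_AB\to B$ split as maps of bimodules. Moreover, restriction gives a triangle equivalence $\sgr B\to\sgr A$.}

\Pf The $B$-module $DB$ is projective, hence injective over $A$. So $B$ is also projective as a right $A$-module. Induction is left adjoint to restriction on the stable categories, so the unit and counit are stable isomorphisms. Let $L$ be either of the two bimodules. It is projective on each side, and it follows that $L$ tensored with any module is projective. Therefore $\mathrm{Tor}_1(L,S'\otimes S)$ vanishes over the enveloping algebra for every simple bimodule $S'\otimes S$, and $L$ is projective. It is then injective too. The last claim holds because the unit and counit are homogeneous. \eop

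\medskip
The next statement is a form of Rouquier's transfer of gradings \cite{Ro}.

\no\label{gradable}\textbf{Corollary} {\it Let $A$ be a graded selfinjective algebra without simple blocks. After multiplying all degrees of $A$ by a positive integer, the members of a given simple-minded system in $\smd A$ are gradable.}

\Pf Apply \ref{real} with trivial gradings, and let $X$ be a member. For $t\in k^*$ let $X_t$ be its twist by $c\mapsto t^{\deg c}c$. The modules $Y_t=B\otimes_AX_t$ form an algebraic family with constant composition factors, and $Y_1=S\oplus Q$ with $S$ simple and $Q$ projective. The multiplicity of an indecomposable projective as a summand of $Y_t$ is the rank of an element of its socle acting on $Y_t$. So $Q$ is a summand of $Y_t$ for almost all $t$. For these $t$ we get $Y_t\simeq Y_1$ and $X_t\simeq X$. Thus the algebraic group of pairs $(t,X\xrightarrow{\sim}X_t)$ maps onto $k^*$. It has a cocharacter lying over a positive power of $t$, whose weight spaces grade $X$. \eop

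\subsection{The symmetric case}\label{sym}

\no From here until \ref{vanish}, $A\subseteq B$ is a stable extension in which $A$ is basic and has a symmetrizing form $\lambda$ of degree $a\ne0$. Homogeneous elements of nonzero degree are nilpotent.

Let $J$ be the radical of $A$ and $n=|A|$. Fix a basis $\mathcal B$ of $A$ consisting of orthogonal primitive idempotents $e_1,\dots,e_n$ of degree zero and homogeneous elements of $J$. Let $b^*$, for $b\in\mathcal B$, be the dual basis; thus $\deg b^*=a-\deg b$. The characters of $A$ are $\chi_i=\lambda(-\,e_i^*)$. The Casimir element $\sum b\otimes b^*=\sum g_{bb'}\,b\otimes b'$ is symmetric. For $u\in A$ we have
$$\sum\lambda(ub)b^*=u,\qquad\sum ub\otimes b^*=\sum b\otimes b^*u,\qquad\sum bu\otimes b^*=\sum b\otimes ub^*.$$
For $w\in B$ put $\tau(w)=\sum bwb^*$. Then $\tau$ vanishes on $[A,B]$. For $u,w\in A$, the scalar $\lambda(u\tau(w))$ is the trace of $t\mapsto utw$ on $A$. So $\tau(J)=0$ as well.

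We use twice the following fact. A nilpotent element, acting from the left on a projective bimodule, has Hattori--Stallings trace zero as an endomorphism of the right module. This is clear for the bimodules $Ae\otimes e'A$.

The first part of the next lemma is a graded form of a result of Liu \cite{Li}.

\no\label{form}\textbf{Lemma} {\it $(1)$ The form $\lambda$ extends to a symmetrizing form of $B$ of degree $a$, again written $\lambda$. The graded $A$-bimodule $P=A^\perp$ is projective, and $B=A\oplus P$.

$(2)$ Let $\mathcal P$ be a homogeneous basis of $P$. There are scalars $E_{xy}=E_{yx}$ for $x,y\in\mathcal P$, vanishing unless $\deg x+\deg y=-a$, such that for all $u,u'\in B$}
\begin{equation}\label{cas}
\lambda(uu')=\sum_b\lambda(ub)\lambda(b^*u')+\sum_{b,c,x,y}E_{xy}\,\lambda(u\,bxc)\,\lambda(c^*yb^*u').
\end{equation}

\Pf (1) For $w\in B$, let $\mathrm{hs}(w)\in A/[A,A]$ be the Hattori--Stallings trace of $w$ acting on the right $A$-module $B$. Then $\lambda\circ\mathrm{hs}$ is a trace on $B$ of degree $a$. By \ref{bim} and the fact above, $\mathrm{hs}(w)=w$ for $w\in A_a$. So this trace extends $\lambda$, and $P\simeq B/A$.

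The radical of the extended form is an ideal $I$ of $B$ contained in $P$. By \ref{bim}, the map $B\otimes_AI\otimes_AB\to I$ splits. So $I\to B$ factors through the projective-injective bimodule $B\otimes_AP\otimes_AB$. If $I\ne0$, the injective hull of a simple subbimodule of $I$ therefore embeds in $B$. Then $B$ has a separable block, which is excluded.

(2) Identify $P\otimes P$ with $\End_k(P)$ by means of $\lambda$. Then $x\otimes y\mapsto\sum bxc\otimes c^*yb^*$ is Higman's trace map for the symmetric algebra $A^e$. As $P$ is projective, it induces an isomorphism $P\otimes_{A^e}P\to\End_{A^e}(P)$. It commutes with the flip of the two factors, so the preimage of the identity is invariant under the flip.

Choose a bimodule section $x\mapsto\sum x'\otimes x''$ of $A\otimes P\to P$. Then $x\otimes y\mapsto\sum x''y'\otimes y''x'$ is a section of $P\otimes P\to P\otimes_{A^e}P$ which commutes with the flip. So the identity has a symmetric preimage in $P\otimes P$. Let $\sum E_{xy}\,x\otimes y$ be its component of degree $-a$. Then $\sum E_{xy}\,bxc\otimes c^*yb^*$ is the Casimir element of $P$, which gives (\ref{cas}). \eop

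\no\label{idem}\textbf{Lemma} {\it $(1)$ The element $z=\sum E_{xy}\,\tau(xy)$ is zero.

$(2)$ The formula $\pi(w)=w+\sum E_{xy}\,y\,\tau(w)\,x$ defines an idempotent operator of rank $|B|$ on $\overline B=B/([A,B]+J)$.}

\Pf (1) Put $\sum\alpha_i\otimes\beta_i=1\otimes1+\sum E_{xy}\,bx\otimes yb^*$, and let $\pr:B\to A$ be the projection along $P$. By (\ref{cas}), the Casimir element of $B$ is $\sum\alpha_ic\otimes c^*\beta_i$. Hence $w=\sum\alpha_i\,\pr(\beta_iw)=\sum\pr(w\alpha_i)\beta_i$ for $w\in B$. It follows that $\sum w\alpha_i\otimes\beta_i=\sum\alpha_i\otimes\beta_iw$ in $B\otimes_AB$. In particular $1+z=\sum\alpha_i\beta_i$ is central.

The element $w_0=\sum E_{xy}xy$ has degree $-a$, so it is nilpotent. We have $z(1+z)=\sum\alpha_icw_0c^*\beta_i$. For $u\in B$, the scalar $\lambda(uz(1+z))$ is therefore the trace of $t\mapsto utw_0$ on $B$, which is zero. So $-z$ is a central idempotent. On each $B$-module, $z=\tau(w_0)$ acts as a Higman trace, so it factors through a projective $A$-module. All $zB$-modules are thus projective, and $z=0$.

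(2) By the identity in $B\otimes_AB$, the rule $w\mapsto\sum\beta_iw\alpha_i$ defines a map $B/[B,B]\to B/[A,B]$. By (1), it is a section of the natural projection. So $\pi$ is an idempotent on $B/[A,B]$ with image isomorphic to $B/[B,B]$. It fixes the image of $J$, and its rank on $\overline B$ is $\dim B/([B,B]+J)$.

It remains to see that $[B,B]+J=[B,B]+\mathrm{rad}\,B$; compare \cite{LZZ}. The inclusion $\subseteq$ holds because the elements of $J$ are nilpotent. Let $w\in\mathrm{rad}\,B$. As $w$ is nilpotent, $\mathrm{hs}(w)$ lies in the image of $J$. Its class in $B/[B,B]$ is the Hattori--Stallings trace of $w$ on $B\otimes_AB$. This equals $w$, by \ref{bim}. \eop

\section{The proof of the main results}

Most of this section is taken up by the following statement.

\medskip\noindent\textbf{Theorem}\ \ {\it For a stable extension as in \ref{sym}, we have $|A|=|B|$.}

\medskip
Multiplying all degrees by $12$, we assume that $12$ divides $a$. We attach a number $Z(\Delta)$ to each graph $\Delta$ on a torus (\ref{sums}), and show that contracting edges changes it only by a multiple of a high power of the characteristic (\ref{moves}). Up to such errors, its value on the square grid is $|B|-|A|$ (\ref{value}) and is killed by $a/12$ (\ref{vanish}). The results of the introduction are deduced in \ref{last} and \ref{lastprop}.

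\subsection{Congruences}

Let $p$ be the characteristic of $k$. If $p>0$, let $W$ be the ring of Witt vectors of $k$, let $[t]\in W$ be the Teichm\"uller lift of $t\in k$, and let $N$ be a power of $p$. If $p=0$, put $W=k$, $[t]=t$ and $N=1$; all congruences below are then equalities. Let $G$ be cyclic of order $N$. The sign $\equiv$ without a modulus means congruence modulo $pN$. For divisors $m,m'$ of $N$ we have:

\smallskip
(C1) If $u\equiv v\pmod{pm}$, then $u^{m'}\equiv v^{m'}\pmod{pmm'}$.

(C2) Let $w,w'$ be finitely supported invariant functions from a $G$-set to $W$. If $w(\omega)\equiv w'(\omega)\pmod{p|G_\omega|}$ for all $\omega$, then $\sum w(\omega)\equiv\sum w'(\omega)$. The same holds for a subgroup $H$, with modulus $p|H|$.

(C3) If square matrices $U,U'$ over $W$ are congruent modulo $p$, then $\tr U^m\equiv\tr U'^m\pmod{pm}$. In particular, $\tr U^m$ is congruent to $r$ if $U$ reduces to an idempotent of rank $r$, and to $0$ if $U$ reduces to a nilpotent matrix.

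\smallskip
Here (C1) is the binomial theorem, and (C2) follows by summing over orbits. For (C3), expand the traces as sums over closed paths, let $\Z/m$ rotate the paths, and use (C1) and (C2).

\subsection{State sums}\label{sums}

\no\emph{States and weights.} A \emph{graph} is a finite graph embedded in an oriented torus. A \emph{subgraph} is a nonempty set of edges together with their end points. A \emph{side} is an oriented edge, and a \emph{corner} is a sector between two consecutive half-edges at a vertex. The \emph{regions} are the components of the complement, completed to compact surfaces by their sides and corners. Each side belongs to the region on its left. A boundary circle is thus a cyclic sequence of sides and corners, running counterclockwise if the region is a disc.

A \emph{state} $\omega$ of a graph $\Delta$ is a subgraph $\Gamma$ with a label from $\mathcal P$ on each half-edge and a label from $\mathcal B$ on each corner of $\Gamma$. Its \emph{weight} $w(\omega)\in W$ is the product of the following factors.
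\begin{itemize}
\item An edge with labels $x,y$ gives $[E_{xy}]$.
\item A vertex with labels $x_1,c_1,\dots,x_r,c_r$ in counterclockwise order gives $[\lambda(x_1c_1^*\cdots x_rc_r^*)]$.
\item A disc region with boundary labels $c_1,\dots,c_r$ gives $[\lambda(c_1\cdots c_r)]$.
\item An annular region with boundary circles $\partial_1,\partial_2$ gives
\begin{equation}\label{ann}
\sum_{i,j}\dim(e_iAe_j)\prod_{c\text{ on }\partial_1}[\chi_i(c)]\prod_{c\text{ on }\partial_2}[\chi_j(c)].
\end{equation}
\item Every other region gives $0$.
\end{itemize}
Put $Z(\Delta)=\sum_\omega w(\omega)$. Note that a vertex of valency one gives $0$, because $P=A^\perp$. An annulus gives $0$ unless all its labels are among the $e_i$.

\no\emph{Heights.} Suppose that the torus is $\mathbb R^2/L$, that the edges of $\Delta$ are straight, and that all their directions are multiples of $30^\circ$. An \emph{arc} is an embedded path inside a region, joining an interior point of a side $d$ to an interior point of a side $d'$.

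Let $\gamma$ be a corner or an arc leading from $d$ to $d'$. Consider the path which runs along $d$, passes through $\gamma$, and continues along $d'$. Let $\rot(\gamma)$ be its total turning, counted in full turns. For a corner of angle $\vartheta$ this is $\frac12-\frac{\vartheta}{360^\circ}$. For an arc and its reverse, $\rot(\gamma)+\rot(\bar\gamma)=1$.

Let $h$ be an integer-valued function on the sides of the preimage of $\Gamma$ in $\mathbb R^2$, such that $h(d+\ell)=h(d)+\phi(\ell)$ for a homomorphism $\phi:L\to\Z$, the \emph{flux}. Lifting $\gamma$ to the plane, we define
$$\deg\gamma=h(d')-h(d)+a\,\rot(\gamma).$$
We call $h$ a \emph{height function} for a state if the following hold.

\smallskip
(H1) The label of each corner $\gamma$ has degree $\deg\gamma$.

(H2) $h(d)-h(\bar d)=\deg x+a/2$ for each side $d$, where $\bar d$ is the opposite side and $x$ labels the initial half of $d$.

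\smallskip
A \emph{graded state} is a state with a height function, taken modulo constants. Its weight is defined as before, except that in (\ref{ann}) we replace $A$ by $A_{\deg\gamma}$, where $\gamma$ is an arc from $\partial_1$ to $\partial_2$.

This is independent of $\gamma$. Indeed, we may assume that all labels of the annulus have degree zero. Then sliding an end of $\gamma$ past a corner does not change $\deg\gamma$, and any two such arcs are related by slides. It is also independent of the order of the two circles, because $e_iA_\delta e_j$ is dual to $e_jA_{a-\delta}e_i$.

For a function $\Psi$ on graded states, put $\langle\Psi\rangle_\Delta=\sum\Psi(\omega)w(\omega)$. Let $Z_\phi(\Delta)$ be the total weight of the graded states of flux $\phi$.

\no\label{heights}\textbf{Lemma} {\it Only finitely many graded states have nonzero weight, and $Z(\Delta)=\sum_\phi Z_\phi(\Delta)$.}

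\Pf If a state has weight zero, so have all graded states over it. Fix a state of nonzero weight. Take the sides as nodes, and link the two sides of each edge and the two sides at each corner. Add one link across each annulus. This is a cell decomposition of the torus, with one $2$-cell for each vertex and each region.

Conditions (H1) and (H2) prescribe the increments of $h$ along all links except those across annuli. The two conditions (H2) at an edge agree, because $\deg x+\deg y=-a$. The increments add up to zero around each region: the degrees of its labels add up to $a$ for a disc and to $0$ for an annulus, while the numbers $\rot(\gamma)$ of its corners add up to $1$ and $0$ by Gauss--Bonnet. At a vertex of valency $r$ we have $\sum\deg x_i+\sum(a-\deg c_i)=a$, and the numbers $\rot(\gamma)$ add up to $r/2-1$. Hence
$$\sum\deg c_i-a(r/2-1)=\sum(\deg x_i+a/2),$$
and the increments add up to zero there too.

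So each choice of degrees for the links across the annuli comes from exactly one height function modulo constants. Now use $\dim e_iAe_j=\sum_\delta\dim e_iA_\delta e_j$. \eop

\subsection{Cutting, contracting and deleting}\label{moves}

In this subsection $G$ acts freely on the torus by translations and preserves $\Delta$. It then acts on states and on graded states, and preserves their weights.

\no\label{cut}\emph{Cuts.} A \emph{cut state} is a state or a graded state together with finitely many disjoint arcs, the \emph{cuts}, and a label from $\mathcal B$ for each of the two orientations of each cut. The cuts divide the regions into \emph{pieces}. The label of an oriented cut $\gamma$ is a boundary label of the piece on its left. In the graded case it is required to have degree $\deg\gamma$. The weight is defined as before, with pieces in place of regions and with a further factor $[g_{bb'}]$ for each cut labelled $b,b'$.

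\medskip\noindent\textbf{Lemma} {\it Let $\omega$ be a cut state fixed by a subgroup $H\le G$, and let $\Sigma$ be an $H$-invariant set of further cuts. The sum of the weights obtained from all labellings of $\Sigma$ is congruent to $w(\omega)$ modulo $p|H|$.}

\Pf We use induction on $|\Sigma|$. Suppose that $\Sigma=\Sigma_1\sqcup\Sigma_2$ with both parts invariant and nonempty. For each labelling $\beta$ of $\Sigma_1$, remove $\Sigma_2$ by the induction hypothesis for the stabilizer $H_\beta$. By (C2), this does not change the total modulo $p|H|$. Then remove $\Sigma_1$.

So let $\Sigma$ be one orbit. Let $R$ be a piece of $\omega$ which meets $\Sigma$, let $H'$ be its stabilizer, and put $m=|H'|$. The pieces meeting $\Sigma$ are the $|H|/m$ translates of $R$, and they contribute equal factors. By (C1), it suffices to compare the factors of $R$ modulo $pm$. The surface $R/H'$ is cut by a single arc into one or two parts, and the new pieces of $R$ are finite coverings of these parts. There are five cases.

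(a) \emph{Some part has negative Euler characteristic.} Then so has $R$, and both factors are zero.

(b) \emph{All parts are annuli.} Then $R$ has negative Euler characteristic, so its factor is zero. A nonzero term after cutting would need labels $e_i,e_j$ on a cut. But $g_{e_ie_j}=0$, because $a\ne0$.

(c) \emph{The parts are two discs.} Then $m=1$, and we use $\sum_b\lambda(ub)\lambda(b^*u')=\lambda(uu')$ for $u,u'\in A$. In the graded case, the prescribed degrees around any disc add up to $a$. So the restriction on $\deg b$ omits only terms which vanish.

(d) \emph{The parts are a disc and an annulus.} Then $R$ is an annulus, and $m$ discs are cut off along one boundary circle, say $\partial_1$. Let $u$ be the product of the old labels of such a disc. In each term of (\ref{ann}), cutting replaces a factor $[\chi_i(u)]^m$ by the $m$-th power of $\sum[\lambda(ub)][g_{bb'}][\chi_i(b')]$. This sum reduces to $\chi_i(u)$ modulo $p$, and (C1) applies. In the graded case, use an arc from $\partial_1$ to $\partial_2$ which avoids $\Sigma$.

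(e) \emph{There is one part, a disc.} Then $R$ is an annulus, cut into a ring of $m$ discs. Let $u_1,u_2$ be the products of the old labels of one disc along $\partial_1$ and $\partial_2$. The new factor is $\tr U^m$, where $U$ reduces to the matrix of $t\mapsto u_1tu_2$ on $A$, or on $A_{\deg\gamma}$ in the graded case. If some label lies in $J$, this operator is nilpotent and (\ref{ann}) is zero. Otherwise it is an idempotent whose rank is (\ref{ann}). Apply (C3). \eop

\medskip
By (C2), we may therefore insert cuts which depend equivariantly on the subgraph, without changing $Z(\Delta)$ modulo $pN$. The same holds for $\langle\Psi\rangle_\Delta$ if $\Psi$ is integer-valued and $G$-invariant.

\no\label{contract}\textbf{Lemma} {\it Let $F$ be a $G$-invariant set of pairwise disjoint edges of $\Delta$, none of which is a loop, and let $\Delta/F$ be obtained by contracting them.

$(1)$ $Z(\Delta)\equiv Z(\Delta/F)$.

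$(2)$ Suppose that $\Delta$ and $\Delta/F$ have straight edges as above, and that the contraction keeps the directions of the edges outside $F$. Let $\Psi$ be integer-valued and $G$-invariant, and let it depend only on $\Gamma\setminus F$ and on the heights of the sides of $\Gamma\setminus F$. Then $\langle\Psi\rangle_\Delta\equiv\langle\Psi\rangle_{\Delta/F}$.}

\Pf Given $\Gamma'=\Gamma\setminus F$, call $e\in F$ \emph{active} if both of its ends meet $\Gamma'$. A subgraph containing an inactive edge of $F$ has a vertex of valency one and can be ignored. In particular $\Gamma'\ne\emptyset$.

Draw an active edge $e$ from a vertex $v$ on the left to a vertex $v'$ on the right. Whether or not $e$ belongs to $\Gamma$, insert one cut just below $e$ and one just above it, each joining the nearest sides of $\Gamma'$. Let $f$ and $f'$ be the labels of the lower and upper cut which face away from $e$. The data outside these cuts form a state $\omega'$ of $\Delta/F$, in which $f$ and $f'$ label the two new corners. The outer pieces are the regions of $\omega'$, and have the same factors.

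For fixed $\omega'$, the sum over the remaining data is a product of local sums, one for each active edge. Write the factor of the contracted vertex as $[\lambda(uf^*u'f'^*)]$, where the words $u$ and $u'$ come from $v$ and $v'$. We compute the local sum modulo $p$.

If $e\notin\Gamma$, there is a quadrilateral between the cuts, and we get
$$\sum_{c,c'}\lambda(uc^*)\,\lambda(u'c'^*)\,\lambda(cf^*c'f'^*)=\sum_{c'}\lambda(f'^*uf^*\,c')\,\lambda(c'^*u').$$
If $e\in\Gamma$, there are two triangles, and we get
\begin{align*}
&\sum E_{xy}\,\lambda(uc_1^*xc_2^*)\,\lambda(u'c_3^*yc_4^*)\,\lambda(c_4c_1f^*)\,\lambda(c_2c_3f'^*)\\
&\qquad=\sum E_{xy}\,\lambda(f'^*uf^*\,c_4xc_3)\,\lambda(c_3^*yc_4^*u').
\end{align*}
By (\ref{cas}), the two expressions add up to $\lambda(uf^*u'f'^*)$. As $G_{\omega'}$ permutes the active edges freely, (C1) and (C2) give (1).

In the graded case, each of the two cuts has the same turning as the corner which replaces it. So $\omega'$ is a graded state, and it determines $\Psi$. Every nonzero term of the local sums is compatible with exactly one extension of the heights to the sides of $e$, if present. This is the calculation of \ref{heights}, applied to the cells of $v$, $v'$ and the small discs. The local sums are therefore the same as before. \eop

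\no\label{loop}\textbf{Lemma} {\it Deleting a $G$-orbit of loops, each of which bounds a disc region of $\Delta$ by itself, does not change $Z(\Delta)$ modulo $pN$. The same holds for deleting one of two edges that bound a disc region with two corners, together with its translates, provided that the two ends of the edge are distinct.}

\Pf Let $\Gamma$ contain one of the loops. If its vertex meets no other edge of $\Gamma$, a nonzero weight forces the label of the outer corner to have degree $-a$. As the outer region is not a disc, the weight is zero.

Otherwise, insert a cut around each such loop of $\Gamma$, with outer label $f$. Let $u$ be the rest of the word at the vertex. Modulo $p$, the sum over the labels inside the cut is
$$\sum E_{xy}\,\lambda(uc_1^*xc^*yc_2^*)\,\lambda(c)\,\lambda(c_2c_1f^*)=\lambda(uf^*z)=0,$$
by \ref{idem}(1). By (C1) and (C2), the subgraphs which contain at least one of the loops contribute zero modulo $pN$.

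For the second claim, use \ref{contract} backwards to join the two edges at one end in a new trivalent vertex. Then contract one of the two edges, and delete the other, which has become a loop. \eop

\subsection{The value on the square grid}\label{value}

Let $\Delta_4$ be the $N\times N$ square grid on $\mathbb R^2/N\Z^2$, and let $G$ act by vertical translations.

\medskip\noindent\textbf{Proposition} {\it $Z(\Delta_4)\equiv|B|-|A|$.}

\Pf Contract $N-1$ orbits of horizontal edges, and then delete $N-1$ orbits of vertical edges. By \ref{contract} and \ref{loop}, we are reduced to the grid of width one. It has vertices $v_j$ for $j\in\Z/N$, a horizontal loop at each $v_j$, and vertical edges $t_j$ from $v_j$ to $v_{j+1}$. If $t_j\in\Gamma$, insert a horizontal cut which runs from $t_j$ around the torus back to $t_j$. We ignore subgraphs with a vertex of valency one.

Let $V=k^n\oplus(P\otimes A)$, with basis consisting of vectors $\varepsilon_i$ and $x\otimes b$. We record one basis vector between $v_j$ and $v_{j+1}$. If $t_j\in\Gamma$, we record $x\otimes b$, where $x$ labels the upper half of $t_j$ and $b$ the upper side of the cut. Otherwise this level lies in an annulus between two loops, and we record $\varepsilon_i$ if the label on its lower boundary is $e_i$.

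Assign to row $j$ the factors of $v_j$, of its loop, of the discs at $v_j$, of an annulus just below its loop, and of $t_j$ and its cut. Summing over the labels that are not recorded gives a matrix $\widetilde U$ over $W$, in which an empty row contributes $\varepsilon_i\mapsto\varepsilon_i$. The empty subgraph is not allowed, so
$$Z(\Delta_4)\equiv\tr\widetilde U^N-n.$$
By (C3), it suffices to show that the reduction $U$ of $\widetilde U$ is an idempotent of rank $|B|$.

Define $\psi:V\to\overline B$ and $\xi:\overline B\to V$ by $\psi(\varepsilon_i)=e_i$, $\psi(x\otimes b)=xb$ and
$$\xi(w)=\sum_i\lambda(we_i^*)\,\varepsilon_i+\sum_{b',x',y}E_{x'y}\,\lambda(\tau(w)b'x')\,y\otimes b'^*.$$
By the rules for the Casimir element, $\psi$ maps the second sum to $\sum E_{x'y}\lambda(wb'x'c)\,c^*yb'^*$. By (\ref{cas}), this is the component of $w$ in $P$. Hence $\psi\xi=1$.

Let $w$ be the image under $\psi$ of the basis vector below a row. Suppose first that the loop is absent. If both vertical edges are present, let $x'$ label the upper half-edge at $v_j$, and let $b'$ label the lower side of the upper cut. The vertex and the quadrilateral give
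$$\sum_{c,c'}\lambda(xc^*x'c'^*)\,\lambda(bc'b'c)=\lambda(\tau(xb)b'x').$$
Together with the empty row, this contributes $\xi(w)$.

Now let the loop be present, with labels $l$ on the left of $v_j$ and $r$ on the right. Sum over the labels below the loop. The letters between $l$ and $r$ in the word of $v_j$ then become
$$\sum_{c,c'}\lambda(bcc')\,c^*xc'^*=\tau(xb)\qquad\text{or}\qquad\sum_{i'}\dim(e_iAe_{i'})\,e_{i'}^*=\tau(e_i),$$
according as the lower edge is present or not. So the lower part of the word is $w'=\sum E_{lr}\,l\,\tau(w)\,r=\pi(w)-w$. If the upper edge is absent, the weight of $\varepsilon_i$ is $\lambda(w'e_i^*)$. If it is present, the vertex and the upper triangle give
$$\sum_{c,c'}\lambda(w'c^*x'c'^*)\,\lambda(cc'b')=\lambda(\tau(w')b'x').$$
These two cases contribute $\xi(w')$. Thus $U=\xi\pi\psi$, and \ref{idem}(2) completes the proof. \eop

\subsection{The comparison with the hexagonal grid}\label{vanish}

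\no\emph{The three grids.} Let $u_1,u_2,u_3$ be the unit vectors at angles $0^\circ,120^\circ,240^\circ$. The hexagonal grid with these edge directions has translation lattice spanned by $\ell_2=u_2-u_1$ and $\ell_3=u_3-u_1$. Let $\Delta_6$ be its quotient by $L=N\Z\ell_2+N\Z\ell_3$, and let $G$ act through translation by $\ell_3$. An edge or side parallel to $u_i$ has \emph{type} $i$.

Shrinking the edges of type $1$ gives the rhombic grid $\Delta_\diamond$ spanned by $u_2$ and $u_3$, and \ref{contract}(2) applies. An orientation-preserving linear map takes $\Delta_\diamond$ to $\Delta_4$. We use these maps to identify the three lattices of periods.

The linear map changes the counterclockwise angle from type $2$ to type $3$ from $120^\circ$ to $90^\circ$. So it lowers $\rot(\gamma)$ by $\frac1{12}$ if $\gamma$ leads from type $2$ to type $3$, raises it by $\frac1{12}$ in the opposite case, and otherwise leaves it unchanged. Consequently:

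\smallskip
$(*)$ \emph{Adding $a/12$ to all heights of type $3$ is a bijection from the graded states of $\Delta_\diamond$ to those of $\Delta_4$. It preserves weight and flux.}

\no\label{flux}\emph{Only flux zero contributes.} By \ref{contract}(2) and $(*)$, we have $Z_\phi(\Delta_6)\equiv Z_\phi(\Delta_4)$ for every $\phi$. The left side is unchanged if $\phi$ is composed with the rotation of $\Delta_6$ by $120^\circ$, and the right side if it is composed with the rotation of $\Delta_4$ by $90^\circ$. These rotations are
$$\rho:(\ell_2,\ell_3)\mapsto(\ell_3-\ell_2,-\ell_2),\qquad\sigma:(\ell_2,\ell_3)\mapsto(\ell_3,-\ell_2).$$
They generate $SL_2(\Z)$, so every $\phi\ne0$ has an infinite orbit. By \ref{heights}, $Z_\phi\equiv0$ for $\phi\ne0$. With \ref{value}, this gives
$$Z_0(\Delta_6)\equiv|B|-|A|.$$

\no\emph{Maximal heights.} From now on all sums run over graded states of flux zero and nonzero weight. Heights are then functions on the sides in the torus. Let $\mu_i$ be the maximal height of a side of type $i$ of $\Gamma$, if there is one. The differences $\mu_i-\mu_j$ are well defined, integer-valued and $G$-invariant.

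As $\Gamma$ has no vertex of valency one, at most one type is missing from it. Let $Z'$ be the total weight of the states of $\Delta_6$ in which all types occur, and $Z''$ that of the states in which type $1$ is missing. The rotation $\rho$ permutes the types cyclically, so
$$Z_0(\Delta_6)=Z'+3Z''.$$

On $\Delta_4$, the rotation $\sigma$ interchanges the two types. So the sum of $(\mu_2-\mu_3)w$ over the states containing both types is zero. By $(*)$ and \ref{contract}(2), we obtain on $\Delta_6$
\begin{equation}\label{key}
\sum_{\omega\text{ containing types }2,3}\Bigl(\mu_2-\mu_3-\frac a{12}\Bigr)w(\omega)\equiv0.
\end{equation}

Consider the states in which all types occur. By $\rho$, the weighted sums of $\mu_2-\mu_3$, $\mu_3-\mu_1$ and $\mu_1-\mu_2$ are equal. They add up to zero, and $W$ is torsion-free, so each is zero. These states therefore contribute $-\frac a{12}Z'$ to (\ref{key}).

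If type $1$ is missing, $\Gamma$ is a union of parallel zigzag circles. All regions are annuli, so all corner labels have degree zero. The sides along each boundary circle alternate in type, and each corner from type $2$ to type $3$ has $\rot=-\frac16$. By (H1), the height rises by $a/6$ at such a corner. Hence $\mu_2-\mu_3=-a/6$, and these states contribute $-\frac a4Z''$.

So (\ref{key}) says that $\frac a{12}(Z'+3Z'')\equiv0$. By \ref{flux},
$$\frac a{12}\,(|B|-|A|)\equiv0\pmod{pN}.$$
If $p=0$, this is an equality. If $p>0$, it holds for every power $N$ of $p$. Since $a\ne0$, we conclude that $|A|=|B|$. The theorem is proved. \eop

\subsection{The proof of the Main Theorem}\label{last}

\no\label{orbits}\textbf{Proposition} {\it Let $A$ be selfinjective with an aperiodic grading. Every $\nu$-stable simple-minded system in $\sgr A$ has as many $\nu$-orbits as the set of simple graded modules.}

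\Pf Pass to the algebra $A'$ of \ref{orbit}. Representatives of the orbits form a simple-minded system in $\smd A'$. Indeed, they are orthogonal because stable morphisms are sums of homogeneous ones, and they generate because the simple $A'$-modules are gradable. By \ref{real} and the theorem just proved, their number is $|A'|$. \eop

\no\emph{Part $(1)$.} An algebra with an aperiodic grading has no simple block. A simple-minded system $\X$ in $\smd A$ splits along the blocks, so we may assume that $A$ is connected. By \ref{gradable}, we may also assume that its members are graded. By \ref{real} and \ref{bim}, the set $\widetilde\X$ of all their shifts is the image of the simple graded modules under a triangle equivalence $\sgr B\to\sgr A$. By \ref{add}, it is a $\nu$-stable simple-minded system.

Take $r$ and $s\neq0$ as in \ref{slope}, choosing $r$ so that $\nu^r$ also fixes the members of $\X$ as ungraded modules. Comparing composition factors gives $\nu^rX\simeq X\langle s\rangle$ for $X\in\widetilde\X$. So $\widetilde\X$ has $|s|\,|\X|/r$ orbits under $\nu$, while the simple graded modules have $|s|\,|A|/r$. By \ref{orbits}, $|\X|=|A|$.

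\no\emph{Part $(2)$.} If $A$ is as in (1) and the second algebra is selfinjective, the claim follows from (1) and \ref{add}(1). In general we use the two steps of Mart\'{\i}nez-Villa's reduction; see also \cite{AZ,HX}.

(i) \cite[Theorem 2.10]{M1} Let $I$ be the sum of the submodules of $A$ that are nodes, and let $I'$ be its left annihilator. Let $A^\circ$ be the triangular matrix algebra with diagonal entries $A/I$ and $A/I'$ and off-diagonal entry $I$. Then $A^\circ$ has no nodes, is stably equivalent to $A$, and has the same number of non-projective simple modules.

(ii) \cite[Theorem 2.6]{M3} The Frobenius part of an algebra $\Lambda$ is $e\Lambda e$, where $\Lambda e$ is the sum of the indecomposable projectives that remain projective under all positive powers of $\nu$. If two algebras without nodes and simple blocks are stably equivalent, their Frobenius parts are stably equivalent selfinjective algebras without simple blocks. If these have the same number of simple modules, the two algebras have the same number of non-projective simple modules.

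Apply (i) to both algebras and discard simple blocks. It is enough to see that the Frobenius part $A^\flat$ obtained from $A$ has an aperiodic grading. If $A$ is as in (1), then $A^\flat$ is Morita equivalent to the product of the blocks of $A$ of Loewy length at least three. In the other case, $I$ and $I'$ are homogeneous and $I$ lies in the radical. So $A^\circ$ and $A^\flat$ are non-negatively graded with semisimple part of degree zero. As $A^\flat$ has no simple block, its grading is aperiodic by \ref{slope}. \eop

\subsection{The proof of the Proposition in the introduction}\label{lastprop}

If $S$ has no simple block, the indecomposable projective $T(S)$-modules have length at least three. So in cases (1) and (2), Lemma \ref{add} applies to the equivalence $\sgr T(S)\to\sgr T(R)$. It gives a $\nu$-stable simple-minded system in $\sgr T(R)$ with $|S|$ orbits. By \ref{orbits}, $|S|=|R|$.

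In case (3), the algebras $T(R)$ and $T(S)$ are stably equivalent, by \cite[Theorem 1.5]{W2} in the form of \cite[Theorem 4.3]{CW}. (For left modules one passes to the opposite of $S$, which does not change $|S|$.) The Main Theorem gives $|R|=|T(R)|=|T(S)|=|S|$. \eop

\section{Examples}

\subsection{Algebras covered by the Main Theorem}

The Auslander--Reiten conjecture holds for every stable equivalence involving one of the following algebras, in every characteristic.

\no Any algebra $kQ/I$, where $I$ is an admissible ideal which is homogeneous for some positive degrees of the arrows. Examples are the monomial algebras, the finite-dimensional Koszul algebras, and the algebras with radical cube zero.

\no Any trivial extension $T(R)$, and any tensor product $T(R)\otimes C$ with $C$ selfinjective. These algebras are non-negatively graded, and no block lies in degree zero, so \ref{slope} applies.

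\no Any block of a symmetric group. By \cite{HM}, such a block is graded and has a symmetrizing form whose degree is twice its weight. The blocks of weight zero are simple.

\subsection{The hypotheses of the Proposition}\label{sharp}

The word ``good'' cannot be omitted in (3). By \cite{O}, over a suitable algebraically closed field of characteristic two there are a symmetric algebra $R$ and a non-projective module $M$ with $\Ext^i_R(M,M)=0$ for all $i>0$. The self-orthogonal generator $R\oplus M$ is a Wakamatsu-tilting module, and it has more than $|R|$ non-isomorphic indecomposable summands.

Simple blocks have to be excluded in (2). The repetitive categories of $k$ and of $k\times k$ are both semisimple with countably many simple objects, so they are equivalent as additive categories.

\end{document}
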